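\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,esint,geometry,hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{setup*}{Main Setup}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ff}{\mathfrak f}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}

\title[Log Calabi--Yau manifolds with complete metrics]{Log Calabi--Yau manifolds with complete metrics: decomposition, Albanese map and fundamental group}
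\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Beauville--Bogomolov theorem is false for projective log Calabi--Yau manifolds $(X,D)$. We show that a decomposition does exist when $X\setminus D$ carries a complete Ricci flat K\"ahler metric in a rational class of $X$, whatever its behavior at infinity. A finite \'etale cover of the pair is then the product of a simply connected Calabi--Yau manifold with a flat unitary bundle of rationally connected pairs over an abelian variety. Consequently the Albanese map of $X$ is locally trivial and $\pi_1(X\setminus D)$ is virtually abelian. The proof has two independent parts: a pair which does not decompose has a pseudoconcave log canonical place, and a complete polarized metric with nonnegative Ricci curvature has no cusp of finite area.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

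\subsection{The decomposition problem: a brief summary}
By Yau's theorem, a compact K\"ahler manifold with $c_1=0$ carries a Ricci flat K\"ahler metric. This has the following consequences \cite{Bea83}.
\begin{enumerate}
\item {\it Decomposition:} a finite \'etale cover is the product of a torus and a simply connected manifold.
\item {\it Albanese:} the Albanese map is a fiber bundle.
\item {\it Fundamental group:} it is virtually abelian.
\item {\it Bochner principle:} holomorphic tensors are parallel.
\end{enumerate}
For projective klt Calabi--Yau pairs there are similar structure theorems, in which a rationally connected fiber appears \cite{Amb05,CCM21}.

\medskip

A {\it log Calabi--Yau manifold} is here a projective manifold $X$ with a reduced simple normal crossings divisor $D$ such that $K_X+D\sim 0$. For such pairs, $(1)$--$(3)$ break down. The fibers of the Albanese map of $X$ can vary in moduli \cite{BFPT24}. The fundamental group of $M:=X\setminus D$ is virtually nilpotent \cite{FS26,JL26}, but it can be a Heisenberg group. Positive results are known under additional algebraic hypotheses, such as a large torus action \cite{Ros26} or a properness condition on the quasi-Albanese map \cite{Zhu26}.

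Yau's theorem breaks down too. Complete Ricci flat K\"ahler metrics on $M$ have been constructed in many cases \cite{TY90,CL24,LL26}, but they need not exist, cf.\ \cite[Proposition~3.4]{Gue26} and \cite[Theorem~1.2]{LL26}. So one would like to know what such a metric says about $(X,D)$ when it does exist. Collins and Guenancia \cite{CG25} studied this for the Tian--Yau and Collins--Li metrics, using their explicit asymptotics. They found that the quasi-Albanese map of $M$ need not be locally trivial, and they asked whether some version of the decomposition theorem can be expected. The search for such a theorem is pursued in \cite{Gue26}.

\subsection{Main results}
We prove that a complete Ricci flat metric forces the pair to decompose in the way klt pairs do.

\begin{defi}\label{def dec}
The pair $(X,D)$ {\it decomposes} if there is a finite \'etale cover $p:X'\to X$ such that
\[(X',p^{-1}(D))\simeq Z\times \big(\C^g\times (F,D_F)\big)/\Lambda .\]
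Here $Z$ is simply connected with $K_Z\sim 0$, $\C^g/\Lambda$ is an abelian variety, $(F,D_F)$ is a log Calabi--Yau manifold with $F$ rationally connected, and $\Lambda$ acts on $F$ through a compact torus in $\Aut(F,D_F)$.
\end{defi}

\begin{defi}\label{def adm}
A K\"ahler metric $\om$ on $M$ is {\it admissible} if $\om=\theta+dd^c\varphi$, with $\theta$ a smooth closed real $(1,1)$-form on $X$ and $\varphi\in C^\infty(M)$, and if at least one of the following holds:
\begin{itemize}
\item[(a)] a positive multiple of $[\theta]$ is rational (for instance $\theta=0$);
\item[(b)] $\om$ dominates a K\"ahler form on $X$.
\end{itemize}
\end{defi}

The main case is (a), where nothing is assumed about the growth of $\varphi$, the curvature or the volume of balls. For example, the pull back of the standard flat metric of $(\C^*)^2$ by $(z,w)\mapsto (z,we^{h(z)})$ is admissible for every holomorphic function $h$.

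\begin{bigthm}\label{thm A}
Let $(X,D)$ be a log Calabi--Yau manifold. Assume that $M=X\setminus D$ carries a complete admissible K\"ahler metric $\om$ with $\Ric\om\ge 0$.
\begin{enumerate}
\item {\bf [Decomposition]} The pair $(X,D)$ decomposes.
\item {\bf [Albanese]} The map $(X,D)\to \mathrm{Alb}(X)$ is a locally trivial fibration of pairs.
\item {\bf [Fundamental group]} The group $\pi_1(M)$ is virtually abelian.
\item {\bf [Bochner principle]} The factor $Z$ splits off isometrically, with a Ricci flat metric. In particular, suppose $\pi_1(X)$ is finite. Then every section of $\Omega_X^{\otimes m}$ is parallel on $M$. If moreover $D\ne 0$ and the restricted holonomy of $\om$ is irreducible, then $X$ is rationally connected.
\end{enumerate}
\end{bigthm}

Some comments are in order.

\smallskip
{\bf A.1.} The theorem separates the two known counterexamples to the decomposition theorem. Those of \cite{BFPT24} carry no complete admissible Ricci flat metric. Those of \cite{CG25} carry one, and they are rationally connected. They show that $(2)$ cannot be extended to the quasi-Albanese map, nor $(4)$ to logarithmic tensors.

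\smallskip
{\bf A.2.} The monodromy of $\Lambda$ cannot be removed: a non-torsion flat $\C^*$-bundle over an elliptic curve has a complete admissible flat metric. We do not claim that $\C^g$ splits off isometrically, and we do not decompose $(F,D_F)$ further. We do not know whether admissibility can be dropped.

\smallskip
{\bf A.3.} The obstruction we obtain is not a Riemannian one. Let $M_1$ be the $\C^*$-bundle of an ample line bundle on an elliptic curve or on a K3 surface. It has two ends, and the Cheeger--Gromoll splitting theorem rules out a complete Ricci flat K\"ahler metric, cf.\ \cite[Proposition~3.4]{Gue26}. That argument says nothing about $M_1\times(\C^*)^k$, which has one end, whereas Theorem~\ref{thm A} applies to it. Recall also that every finitely generated torsion free nilpotent group is the fundamental group of a complete manifold with positive Ricci curvature \cite{Wei88}.

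\medskip

Theorem~\ref{thm A} rests on an analytic result and an algebraic one. Let $U\subset\C^n$ be the unit polydisc, $U^*:=U\setminus\{z_1=0\}$, and let $d\lambda$ be Lebesgue measure. A {\it cusp} of a K\"ahler $n$-fold $(M,\om)$ is a holomorphic map $\iota:U^*\to M$ with fibers of bounded cardinality, which leaves every compact set as $z_1\to0$, and such that
\begin{equation}\label{cusp}
\iota^*\om=dd^c\phi \ \text{ with $\phi$ psh on $U$},\qquad \iota^*\om^n\ge c\,|z_1|^{-2}d\lambda\ \text{ with } c>0 .
\end{equation}
Thus the punctured discs have finite area, while the volume form has at least a logarithmic pole.

\begin{bigthm}\label{thm B}
Let $M$ be a quasi-projective manifold and let $\om$ be a complete K\"ahler metric on $M$ which is the curvature of a hermitian holomorphic line bundle. If $\Ric\om\ge0$, then $(M,\om)$ has no cusp.
\end{bigthm}

The difficulty is that a cusp may be a very thin part of an end, invisible in the tangent cones at infinity. If rotating $z_1$ extended to a Hamiltonian isometric circle action, its moment map would be a positive superharmonic function. We construct such a function without any symmetry, as the initial velocity of a geodesic ray of K\"ahler potentials. It must tend to zero on most of a large ball, and this contradicts a count of Monge--Amp\`ere mass. The ray is of the type introduced by Ross and Witt Nystr\"om \cite{RWN14}. Our use of Bergman kernels along it follows the idea of Berman and Berndtsson's proof that the K-energy is convex \cite{BB17}.

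\begin{bigthm}\label{thm C}
Let $(X,D)$ be a log Calabi--Yau manifold which does not decompose, and let $\Omega$ trivialize $K_X+D$. There is a holomorphic map $\iota:U\to X$ with the following properties.
\begin{enumerate}
\item One has $\iota^{-1}(D)=\{z_1=0\}$, the fibers of $\iota|_{U^*}$ have bounded cardinality, and $z_1\iota^*\Omega$ is holomorphic and nowhere zero.
\item Let $\theta$ be a smooth $(1,1)$-form on $X$ and let $\varphi\in C^\infty(M)$ satisfy $\theta+dd^c\varphi\ge0$. Then $\varphi\circ\iota\le C(1-\log|z_1|)$ for some $C$. If $\theta=0$, then $\varphi\circ\iota$ is bounded above.
\end{enumerate}
\end{bigthm}

To find $\iota$, we restrict the maximal rationally connected (MRC) fibration to a curve in its base, and we differentiate the nef threshold of a polarization with respect to that polarization. The derivative selects a stratum of $(X,D)$ which is a flat family and whose normal directions are all negative. If the stratum is $X$, the pair decomposes. Otherwise a weighted blow up produces a divisor which is pseudoconcave, in the spirit of \cite{AG62}. Nef thresholds over curves are used in a related way in \cite{CoP21}, and the passage from numerical flatness to local constancy is taken from \cite{Cao19}.

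\section{Preliminaries}

\begin{setup*}
Let $X$ be a projective manifold of dimension $n$ and let $D=\sum D_i$ be a reduced divisor with simple normal crossings such that $K_X+D$ is trivialized by a form $\Omega$. Set $M:=X\setminus D$. The {\it strata} are $X$ and the components of the intersections of the $D_i$. For a stratum $W$, set $D_W:=\sum_{D_j\not\supset W}D_j|_W$, so that $K_W+D_W\sim0$.
\end{setup*}

We write $dd^c=i\partial\bar\partial$, $\om_u=\om+dd^cu$, $\Delta=\mathrm{tr}_\om dd^c$ and $dV=\om^n/n!$.

\subsection{Mean value inequalities}
Consider a complete K\"ahler $n$-fold with $\Ric\ge0$. Let $r$ be the distance to a base point and $B_R:=\{r<R\}$. We use the Bishop--Gromov inequality and the following facts, cf.\ \cite{Li12}.
\begin{itemize}
\item[(M1)] If $f\ge0$ and $\Delta f\ge -ns^{-2}f$ on $B(x,s)$, then $f(x)\le C_n\fint_{B(x,s)}f$.
\item[(M2)] If $f\ge0$ and $\Delta f\le a$ weakly, with $a\ge 0$ constant, then $\fint_{B(x,R)}f\le C_n(f(x)+aR^2)$ for almost every $x$ and all $R$.
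\end{itemize}
The second one follows from $e^{s\Delta}f\le f+as$ and the Li--Yau lower bound for the heat kernel. By (M2) and volume doubling, a superharmonic function with essential infimum $0$ satisfies
\begin{equation}\label{mean zero}
\lim_{R\to\infty}\fint_{B_R}f=0 .
\end{equation}
If $\om$ is the curvature of $L$ and $s\in H^0(L^k)$, then $\Delta|s|^2\ge-nk|s|^2$. So (M1) on $B(x,k^{-1/2})$ gives
\begin{equation}\label{sup bound}
|s(x)|^2\le Ck^n(1+r(x))^{2n}\int_{B(x,1)}|s|^2dV .
\end{equation}

\subsection{Semipositivity}
We need the following form of the Fujita--Kawamata--Viehweg theorem. It follows from \cite{BP08,PT18} on a log resolution; see also \cite[\S6]{CoP21}.

\begin{thm}\label{semipos}
Let $f:Y\to\Gamma$ be a fibration from a normal projective variety to a smooth curve. Let $\Xi\ge0$ be a $\Q$-divisor such that $K_Y+\Xi$ is $\Q$-Cartier and $(Y,\Xi)$ is klt along the general fiber. If $P$ is a Cartier divisor with $P\equiv m(K_{Y/\Gamma}+\Xi+A)$, where $m\ge1$ is an integer and $A$ is an ample $\Q$-divisor, then $f_*\cO_Y(P)$ is nef.
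\end{thm}

In particular, $K_{Y/\Gamma}+\Xi+A$ is nef whenever it is $f$-ample.

\subsection{The MRC fibration}

\begin{lem}\label{mrc}
In the Main Setup, assume that $X$ is not rationally connected. One can choose the MRC fibration $\pi:X\dashrightarrow B$ so that $B$ is projective, $\Q$-factorial and terminal, and some multiple $mK_B$ is trivialized by a section $\sigma$. Set $q:=\dim B$.
\begin{enumerate}
\item Every stratum $W$ dominates $B$, and the pull back $\sigma_W\in H^0(W,(\Omega^q_W)^{\otimes m})$ of $\sigma$ does not vanish in codimension one.
\item A prime divisor of $X$ which does not dominate $B$ dominates a prime divisor $P\subset B$, and has multiplicity one in $\pi^*P$.
\end{enumerate}
\end{lem}

\begin{proof}
The bundles $\Omega_W(\log D_W)$, hence their tensor powers, are semistable of slope zero \cite{CP15,Gue16}. Let $\hat B$ be a smooth model of the base. Then $K_{\hat B}$ is pseudoeffective \cite{GHS03,BDPP13}. Its pull back to $X$ is a pseudoeffective subsheaf of $\Omega_X^q$, so it is numerically trivial. On a resolution of $X\dashrightarrow\hat B$, the pull back of $K_{\hat B}$ is therefore numerically equivalent to a divisor exceptional over $X$. Thus $K_{\hat B}$ has numerical dimension zero, and $\hat B$ has a minimal model $B$ with $K_B\sim_\Q0$ \cite{Dru11,Gon11}.

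Let $W$ be a stratum which dominates $B$, and let $E\subset W$ be a prime divisor which does not. Then $E$ dominates a divisor $P=\{y_1=0\}$ on some smooth model of $B$, with some multiplicity $e\ge 1$. Up to a unit,
\[\sigma=\Big(y_1^{a+1}\,\frac{dy_1}{y_1}\wedge dy_2\wedge\dots\wedge dy_q\Big)^{m},\]
where $a\ge0$, and $a=0$ only if $P$ is a divisor on $B$. As a logarithmic tensor, $\sigma_W$ vanishes along $E$ to order at least $m(e(a+1)-1)$, and at least $me(a+1)$ if $E\subset D_W$. By semistability it cannot vanish along a divisor. Hence $E\not\subset D_W$, $a=0$ and $e=1$. Both statements follow, by induction on the codimension of $W$.
\end{proof}

Let $\mathcal F_W$ be the foliation defined by $\pi|_W$, and let $d=\dim W-q$. Locally, $\sigma_W$ is the $m$-th power of a $q$-form defining $\mathcal F_W$. Wedging with this form gives a map
\begin{equation}\label{pfaff}
\eta_W:\Omega_W^d\longrightarrow\mathcal K_W
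\end{equation}
to a line bundle $\mathcal K_W\equiv K_W$. It is onto exactly where $\sigma_W\ne0$. Since $\pi$ is almost holomorphic, we can fix a dense open set $B_0\subset B_{\rm reg}$ over which $\pi$ is a proper morphism $X_0\to B_0$, smooth on every stratum.

\section{Complete metrics have no cusps}

In this section we prove Theorem~\ref{thm B} by contradiction.

\begin{setup}\label{set cusp}
Let $M$ be a quasi-projective manifold and let $L$ be a hermitian line bundle whose curvature $\om$ is a complete K\"ahler metric with $\Ric\om\ge0$. Let $\iota:U^*\to M$ be a cusp. We omit $\iota$ when pulling back functions.
\end{setup}

If $u\le0$ is $\om$-psh on $M$, then $\phi+u$ extends to a psh function on $U$. Let $\ord(u)$ be the largest $a$ such that $\phi+u-a\log|z_1|^2$ is psh on $U$. It is a generic Lelong number, so it is affine in $u$. After subtracting a multiple of $\log|z_1|^2$ from $\phi$, we have $\ord(0)=0$. The maximum principle in $z_1$ shows that, with $C_0=\sup_{\frac12U}\phi$,
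\begin{equation}\label{schwarz}
u\le0,\ \ord(u)\ge a\quad\Longrightarrow\quad \phi+u\le a\log|2z_1|^2+C_0\ \text{ on }\tfrac12U .
\end{equation}

\subsection{The geodesic ray of a cusp}

\begin{lem}\label{sections}
In Setup~\ref{set cusp}, the following holds.
\begin{enumerate}
\item Given a compact subset of $M$, there is an $\frac\om2$-psh function $\psi\le0$ which vanishes on it and satisfies $\psi\le C-cr$ for some $c>0$.
\item There is an $\om$-psh function $u\le0$ with $\ord(u)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that for $y\in M$ and all large $k$, there is $s\in H^0(M,L^k)$ with $s(y)\ne0$ and $\int|s|^2e^{2r}dV<\infty$. Take a local frame $e$ at $y$ with $|e|^2=e^{-|z|^2+O(|z|^3)}$ and a cut-off function $\chi$. The form $\alpha:=\bar\partial(\chi e^k)$ is exponentially small in $k$. Since $\Ric\om\ge0$, the $\bar\partial$-Laplacian on $L^k$-valued $(0,1)$-forms satisfies $\Box\ge k$. Set $\beta=\Box^{-1}\alpha$ and $v=\bar\partial^*\beta$, so that $\bar\partial\beta=0$ and $\bar\partial v=\alpha$. For $\varrho=\min(r,j)$ we have
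\[k\|e^\varrho\beta\|^2\le2\|e^\varrho v\|^2+C\|e^\varrho\beta\|^2,\qquad
\|e^\varrho v\|^2\le\big(\|e^\varrho\alpha\|+C\|e^\varrho v\|\big)\|e^\varrho\beta\| .\]
Hence $\|e^rv\|\le\|e^r\alpha\|$ for large $k$. By Cauchy's estimate $v(y)$ is exponentially small, and $s=\chi e^k-v$ is as required. By \eqref{sup bound}, $|s|^2\le Ce^{-r}$.

$(1)$ Let $0\le\chi\le1$ be a cut-off function equal to $1$ on the compact set. Choose finitely many sections $s_j\in H^0(L^k)$ as above, with no common zero on $\operatorname{Supp}\chi$ and with $\sum|s_j|^2\le1$. Take $\psi=\delta(1-\chi)\log\sum|s_j|^2$ with $\delta$ small.

$(2)$ Take $s$ as above with $|s|\le1$. Line bundles on $U^*$ are trivial, so $|s|^2e^{k\phi}=|G|^2|z_1|^{2b}$ with $G$ holomorphic on $U^*$ and $b\in\R$. By \eqref{cusp}, $|G|^2|z_1|^{2b-2}$ is integrable on $\frac12U$. Therefore $G$ is meromorphic, of order $\ell>-b$ along $\{z_1=0\}$. The function $u=\frac1k\log|s|^2$ has $\ord(u)=(\ell+b)/k>0$.
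\end{proof}

Let $a_0>0$ be the order obtained in $(2)$. For $0\le a\le a_0$ and $t\ge0$, set
\[u_a:=\sup\{u\ \om\text{-psh};\ u\le0,\ \ord(u)\ge a\},\qquad \Phi_t:=\sup_{0\le a\le a_0}(u_a+at).\]
By \eqref{schwarz}, $u_a$ belongs to the family which defines it, and $u_b$ decreases to $u_a$ as $b\nearrow a$. So $(a,x)\mapsto u_a(x)$ is upper semicontinuous. It follows that $(x,\tau)\mapsto\Phi_{\mathrm{Re}\,\tau}(x)$ is $\om$-psh on $M\times\{\mathrm{Re}\,\tau>0\}$. We have $u_0=\Phi_0=0$, and $0\le\Phi_{t'}-\Phi_t\le a_0(t'-t)$ for $t\le t'$. Finally
\begin{equation}\label{mu}
\mu_t:=\Phi_t/t\ \searrow\ \mu:=\max\{a;\ u_a=0\}\qquad\text{as }t\searrow0 .
\end{equation}

\begin{prop}\label{volume decreases}
For every $t>0$, the function $\Phi_t$ is continuous and $\om_{\Phi_t}^n\le\om^n$.
\end{prop}

\begin{proof}
The statement is local. Fix a coordinate ball and a function $\psi$ as in Lemma~\ref{sections} which vanishes on it. For $\ep>0$ and a large integer $k$, set
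\[w_t:=(k-\ep)\Phi_t+\ep\psi,\qquad \|s\|_t^2:=\int_M|s|^2e^{-w_t}dV,\qquad K_t(x):=\sup_{\|s\|_t\le1}|s(x)|^2,\]
where $s\in H^0(M,L^k)$. Let $\kappa_k:=\sup_MK_0$. Step 2 and Step 3 will show in particular that $\kappa_k>0$. For fixed $\ep$ and $k\to\infty$ we have
\begin{equation}\label{kappa}
\kappa_k\le(1+o(1))(k/2\pi)^n .
\end{equation}
On a compact set, this is the submean value inequality on balls of radius $k^{-1/2}\log k$ in normal coordinates, together with $\psi\le0$. Outside a large compact set, it follows from \eqref{sup bound} and $\psi\le C-cr$.

\medskip
{\bf Step 1.} \emph{The upper bound}
\begin{equation}\label{upper}
K_t\le\kappa_k\,e^{k\Phi_t}.
\end{equation}

Write $L^k=K_M\otimes(L^k\otimes K_M^{-1})$. With the weight $w_{\mathrm{Re}\,\tau}$, the second factor has curvature $k\om+dd^cw+\Ric\om\ge0$ on $M\times\{\mathrm{Re}\,\tau>0\}$. Replacing $M$ by an affine Zariski open subset does not change $K_t$. By Berndtsson's theorem on the plurisubharmonic variation of Bergman kernels \cite{Ber06,GZ15}, the function $\Psi_t:=\frac1k\log(K_t/\kappa_k)$ is $\om$-psh in $(x,\tau)$. In particular it is convex in $t$. Its slopes lie in $[0,a_0]$, and $\Psi_0\le0$. Therefore
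\[\Psi_t=\sup_{0\le a\le a_0}(v_a+at),\qquad v_a:=\inf_{t>0}(\Psi_t-at)\le0 .\]
By Kiselman's minimum principle \cite{Kis78}, $v_a$ is $\om$-psh or identically $-\infty$. So it is enough to prove that $\ord(v_a)\ge a$.

Let $z\in\frac14U^*$ and $t=-\log|4z_1|^2$. Let $\Pi$ be the polydisc with center $z$ and radii $(\frac12|z_1|,\frac14,\dots,\frac14)$. By \eqref{schwarz}, $\phi+\Phi_t\le C_0$ on $\Pi$, hence $k\phi+w_t\le kC_0$ there. The function $|s|^2e^{k\phi}$ is psh, so \eqref{cusp} gives
\[(|s|^2e^{k\phi})(z)\le C\int_\Pi|s|^2e^{k\phi}\,\frac{d\lambda(\zeta)}{|\zeta_1|^2}\le C'e^{kC_0}\|s\|_t^2 .\]
This is where the pole of the volume form is needed. Thus $\phi(z)+\Psi_t(z)$ is bounded above independently of $z$, and $\phi+v_a\le a\log|z_1|^2+C''$ on $\frac14U^*$. This proves \eqref{upper}.

\medskip
{\bf Step 2.} \emph{Continuity.}

Let $x$ lie in a smaller concentric ball. The Ohsawa--Takegoshi theorem gives a local section with $|s(x)|^2=e^{w_t(x)}$ and with norm bounded independently of $x$ and $k$. Cut it off by a function $\chi$, and correct it by the $L^2$ estimate \cite{Dem82} with the extra weight $n\chi\log|z-x|^2$. This is possible if $\ep$ is a large enough constant, because $k\om+dd^cw_t\ge\ep\om/2$. As $\Phi_t$ is bounded, we get $K_t(x)\ge ce^{k\Phi_t(x)}$ with $c>0$ independent of $x$ and $k$. By \eqref{kappa} and \eqref{upper}, the continuous functions $\frac1k\log K_t$ converge uniformly to $\Phi_t$ on the smaller ball.

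\medskip
{\bf Step 3.} \emph{The Monge--Amp\`ere inequality.}

Now $\ep>0$ is arbitrary. Let $h$ be a $C^2$ function near a point $x$ of the ball, with $h\le\Phi_t$, $h(x)=\Phi_t(x)$ and $\om_h(x)>0$. Choose coordinates centered at $x$ and a frame $e$ of $L$ such that $|e|^2e^{-h}=e^{-|z|^2+o(|z|^2)}$. For a cut-off function $\chi$ with small support,
\[\|\chi e^k\|_t^2\le e^{\ep a_0t}\int\chi^2|e|^{2k}e^{-kh}dV=(1+o(1))\,e^{\ep a_0t}\Big(\frac{2\pi}k\Big)^n\frac{\om^n}{\om_h^n}(x).\]
Solve $\bar\partial v=\bar\partial(\chi e^k)$ with the weight $w_t-k_0\Phi_t+n\chi\log|z|^2\le w_t$. Its curvature is at least $\om$ if $k_0$ is a large constant. Then $v(x)=0$, and $\|v\|_t$ is exponentially small in $k$ since $\Phi_t$ is bounded. The holomorphic section $s=\chi e^k-v$ satisfies $|s(x)|^2=e^{k\Phi_t(x)}$. Comparing with \eqref{kappa} and \eqref{upper}, we obtain $\om_h^n\le e^{\ep a_0t}\om^n$ at $x$. Let $\ep\to0$.

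Thus $\Phi_t$ is a viscosity supersolution of $\om_u^n=\om^n$. Since it is continuous and $\om$-psh, the inequality also holds in the sense of Bedford and Taylor, by \cite[Lemma~4.7]{EGZ11} and \cite[Theorem~A]{GLZ19}.
\end{proof}

\subsection{Density of the contact set}

\begin{cor}\label{small density}
The function $\mu$ satisfies $\Delta\mu\le0$ weakly. For every $b\in(0,a_0]$,
\[\lim_{R\to\infty}\frac{\vol(\{u_b=0\}\cap B_R)}{\vol(B_R)}=0 .\]
\end{cor}

\begin{proof}
For $t\le1$, set $\Theta_t=\sum_{j=0}^{n-1}\om_{\Phi_t}^j\wedge\om^{n-1-j}$. Proposition~\ref{volume decreases} says that $dd^c\mu_t\wedge\Theta_t\le0$. Integrate this against $\chi^2(a_0-\mu_t)$, for a cut-off function $\chi$. The Cauchy--Schwarz and Chern--Levine--Nirenberg inequalities give
\begin{equation}\label{energy}
\int\chi^2d\mu_t\wedge d^c\mu_t\wedge\Theta_t\le4a_0^2\int d\chi\wedge d^c\chi\wedge\Theta_t\le C_\chi .
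\end{equation}
One can write $\Theta_t=n\om^{n-1}+t\,dd^c\mu_t\wedge\Theta_t'$, where $\Theta_t'$ is closed and positive and $\om\wedge\Theta_t'\le n\Theta_t$. For a test function $\eta\ge0$,
\[0\ge\int\mu_t\,dd^c\eta\wedge\Theta_t=n\int\mu_t\,dd^c\eta\wedge\om^{n-1}-t\int d\mu_t\wedge d^c\mu_t\wedge dd^c\eta\wedge\Theta_t' .\]
The last term is $O(t)$ by \eqref{energy}, so $\Delta\mu\le0$ by \eqref{mu}.

For $b>0$ the set $\{\mu<b\}=\{u_b<0\}$ is open, and it is not empty because $\ord(0)=0$. So the essential infimum of $\mu$ is zero, and we conclude by \eqref{mean zero}.
\end{proof}

The next proposition contradicts Corollary~\ref{small density}, and so completes the proof of Theorem~\ref{thm B}.

\begin{prop}
There is $b>0$ such that $\vol(\{u_b=0\}\cap B_{2R})\ge\frac12\vol(B_R)$ for all large $R$.
\end{prop}

\begin{proof}
By (M2), there is $A\ge1$ with $\fint_{B_R}|u_{a_0}|\le AR^2/4$ for large $R$. Let $\delta\in(0,1)$ and $b:=a_0\delta/A$. Rescale $\om$ by $R^{-2}$, and consider the $\om$-psh functions
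\[v:=\max(R^{-2}u_b,-\delta),\qquad f:=\max(1+A^{-1}R^{-2}u_{a_0},0).\]
We have $0\le f\le1$ and $\fint_{B_1}f\ge\frac34$.

\medskip
{\bf Step 1.} \emph{One has $f\om_v^n\le\mathbf 1_{\{u_b=0\}}\om^n$.}

Since $u_b\ge(b/a_0)u_{a_0}$, we have $v>-\delta$ wherever $f>0$. Changing a function on a compact subset of $M$ does not change its order. So $u_b$ is maximal on the open set $\{u_b<0\}$, and the usual balayage argument shows that $\om_v^n$ has no mass on $\{-\delta<v<0\}$. Finally, $\mathbf 1_{\{v=0\}}\om_v^n\le\om^n_{\max(v,0)}=\om^n$.

\medskip
{\bf Step 2.} \emph{Comparison of masses.}

Let $0\le\eta\le1$ be smooth, supported in $B_2$ and equal to $1$ on $B_1$, with $|d\eta|\le2$. For $0\le j<n$, set $T_j=\om_v^j\wedge\om^{n-1-j}$ and $m_j=\int_{B_2}\eta^{2j}\om\wedge T_j$. The constants below depend only on $n$.

Let $g$ be $\om$-psh with $0\le g\le\beta\le1$. Integrating by parts in $\int\eta^{2j+2}g\,\om_g\wedge T_j\ge0$ and using Cauchy--Schwarz, we find
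\[\int\eta^{2j+2}dg\wedge d^cg\wedge T_j\le C\beta m_j .\]
We apply this to $g=v+\delta$ and to $g=f$. First,
\[m_{j+1}\le m_j-\int d(\eta^{2j+2})\wedge d^cv\wedge T_j\le Cm_j,\]
so that $m_j\le Cm_0\le C'\int_{B_1}\om^n$. Next,
\[\Big|\int\eta^{2n}f(\om_v^n-\om^n)\Big|=\Big|\sum_j\int d(\eta^{2n}f)\wedge d^cv\wedge T_j\Big|\le C\sqrt\delta\int_{B_1}\om^n .\]
With Step 1, this gives $\int_{\{u_b=0\}\cap B_2}\om^n\ge(\frac34-C\sqrt\delta)\int_{B_1}\om^n$. It remains to choose $\delta$ small.
\end{proof}

\section{Pairs which do not decompose}

This section is devoted to Theorem~\ref{thm C}. If $X$ is rationally connected the pair decomposes, so we may use the notation of Lemma~\ref{mrc}.

\begin{setup}\label{set curve}
Let $\Gamma_0\subset B_{\rm reg}$ be a smooth projective curve meeting $B_0$, and let $\Gamma\to\Gamma_0$ be a finite cover by a smooth curve. A {\it stratum over $\Gamma$} is the normalization $Y$ of a component of the closure of $(W\cap X_0)\times_B\Gamma$ in $X\times\Gamma$, where $W$ is a stratum. It has two projections
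\[\nu:Y\to W\subset X,\qquad f:Y\to\Gamma .\]
We choose $\Gamma$ so that all the maps $f$ have connected and reduced fibers.
\end{setup}

The map $\nu$ is finite, and $Y$ remains normal after any further finite base change. We write $Y_X$ for the stratum over $\Gamma$ given by $W=X$. We also set
\[I(Y)=\{i;\ W\subset D_i\},\qquad D_Y=\nu^*D_W,\qquad d=\dim Y-1,\]
and we let $\ff$ be a fiber of $f$. The general fiber $(F,D_F)$ is a log Calabi--Yau manifold.

The fibers of $f$ are tangent to $\mathcal F_W$, and Pfaff fields extend to the normalization \cite[Proposition~4.5]{ADK08}. So the pull back of \eqref{pfaff} factors as
\begin{equation}\label{factor}
\nu^*\Omega_W^d\longrightarrow\Omega^d_{Y/\Gamma}\longrightarrow\nu^*\mathcal K_W .
\end{equation}
The second arrow is an isomorphism over $B_0$, and $f$ is smooth in codimension one. Hence the zero divisor $V\ge0$ of that arrow is vertical, $K_{Y/\Gamma}+V$ is Cartier, and
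\begin{equation}\label{adj}
K_{Y/\Gamma}+V+D_Y\equiv0 .
\end{equation}

\subsection{Existence of a flat stratum}
A principal bundle on a curve under an algebraic torus has {\it degree zero} if all the line bundles given by characters of the torus have degree zero.

\begin{prop}\label{flat}
In Setup~\ref{set curve}, after an \'etale base change, there is a stratum $Y$ over $\Gamma$ with the following properties.
\begin{enumerate}
\item $(Y,D_Y)\simeq P\times_T(F,D_F)$, where $T$ is an algebraic torus acting faithfully on $(F,D_F)$ and $P\to\Gamma$ is a principal $T$-bundle of degree zero. Moreover $V=0$.
\item There is a $T$-invariant dense open set $T\times F'\subset F\setminus D_F$ such that, for every $i\in I(Y)$, the restriction of $\nu^*\cO_X(D_i)$ to $P\times F'\subset Y$ comes from a line bundle on $\Gamma\times F'$ of negative degree on the curves $\Gamma\times\{y\}$.
\end{enumerate}
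\end{prop}

\begin{proof}
We omit $\nu^*$ for classes coming from $X$. For a stratum $Y$ over $\Gamma$ and an ample class $L\in N^1(X)_\R$, set
\[\lambda_Y(L):=\max\{\lambda;\ L-\lambda\ff\text{ is nef on }Y\},\qquad \bar\lambda_Y(L):=\frac{L^{d+1}\cdot Y}{(d+1)\,L^d\cdot\ff}.\]
The function $\lambda_Y$ is concave and homogeneous of degree one. One has $\lambda_Y\le\bar\lambda_Y$, with equality exactly when $L-\lambda_Y(L)\ff$ is not big.

\medskip
{\bf Step 1.} \emph{The derivative of the nef threshold.}

\begin{claim}\label{derivative}
Assume that $\lambda_Y$ is differentiable at $L$, with differential $\gamma$.
\begin{itemize}
\item[(i)] One has $\gamma(D_j)\le0$ for all $j\notin I(Y)$.
\item[(ii)] If all these numbers vanish, then $\lambda_Y(L)=\bar\lambda_Y(L)$.
\item[(iii)] If $\gamma(D_j)<0$ with $j\notin I(Y)$, then $\lambda_Y(L)=\lambda_{Y'}(L)$ for some stratum $Y'$ over $\Gamma$ mapping onto a component of $\nu^*D_j$.
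\end{itemize}
\end{claim}

\begin{proof}[Proof of Claim~\ref{derivative}]
Let $\Xi\ge0$ be a $\Q$-Cartier $\Q$-divisor on $Y$ such that $(F,\Xi|_F)$ is klt and $\Xi-D_Y\equiv G-\kappa\ff$, with $G\in N^1(X)_\Q$ and $\kappa\in\Q$. We show that
\begin{equation}\label{star}
\gamma(G)\ge\kappa .
\end{equation}
For small rational $\ep>0$, the divisor $\Xi_\ep=V+(1-\ep)D_Y+\ep\Xi$ is klt along the general fiber. Let $L'$ be rational and close to $L$, and let $\lambda<\lambda_Y(L')$ be rational. Then $L'-\lambda\ff$ is ample, and by \eqref{adj}
\[K_{Y/\Gamma}+\Xi_\ep+(L'-\lambda\ff)\equiv L'+\ep G-(\lambda+\ep\kappa)\ff .\]
This class is $f$-ample, hence nef by Theorem~\ref{semipos}. In the limit, $\lambda_Y(L+\ep G)\ge\lambda_Y(L)+\ep\kappa$, which gives \eqref{star}.

(i) Take $\Xi=(1-\delta)(D_Y-\nu^*D_j)$ in \eqref{star} and let $\delta\to0$.

(ii) By homogeneity $\gamma(L)=\lambda_Y(L)$. If $L-\gamma(L)\ff$ is big, there is an effective $\Q$-Cartier divisor $E\equiv L'-\lambda'\ff$ with $L'$ rational and $\lambda'>\gamma(L')$. For small $c>0$, \eqref{star} applies to $\Xi=cE$ and gives $c\gamma(L')\ge c\lambda'$. This is absurd.

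(iii) Suppose not. Then $N=L-\lambda_Y(L)\ff$ is ample on every horizontal component of $\nu^*D_j$. For small $\ep>0$, the class $N+\ep D_j$ is thus positive on the curves in these components and on vertical curves. It is nonnegative on every other curve, since such a curve is not contained in $\nu^*D_j$. So $\lambda_Y(L+\ep D_j)\ge\lambda_Y(L)$ and $\gamma(D_j)\ge0$.
\end{proof}

In case (iii) we have $\lambda_Y\le\lambda_{Y'}$ with equality at $L$. So the two functions have the same differential at $L$ if both are differentiable there. Concave functions are differentiable almost everywhere. Iterating the claim, we see that $\lambda_Y=\min\bar\lambda_{Y'}$ almost everywhere, hence everywhere, where $Y'$ ranges over $Y$ and the strata mapping to it. As the $\bar\lambda_{Y'}$ are rational functions, all the $\lambda_Y$ are differentiable on a dense open set.

Pick a rational class $L$ in this set and iterate the claim starting from $Y_X$. We reach a stratum $Y$ such that
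\begin{equation}\label{signs}
\lambda_Y(L)=\bar\lambda_Y(L),\qquad\gamma(D_i)<0\ \text{ for }i\in I(Y),\qquad\gamma(D_j)=0\ \text{ for }j\notin I(Y).
\end{equation}
After scaling $L$, the divisor $N:=L-\lambda_Y(L)\ff$ is Cartier, nef and $f$-very ample, and $N^{d+1}=0$. Since $\gamma$ is also the differential of $\bar\lambda_Y$ at $L$,
\begin{equation}\label{gamma}
\gamma(G)=\frac{G\cdot N^d}{\ff\cdot N^d}.
\end{equation}
In particular $N^d\cdot D_Y=0$. So every component $E$ of $D_Y$ satisfies $N^d\cdot E=0$, and is horizontal.

\medskip
{\bf Step 2.} \emph{Flatness.}

Let $\mathcal E_m=f_*\cO_Y(mN)$ for $m\ge1$. For small $\ep>0$, the last term in
\[mN+\ff\equiv K_{Y/\Gamma}+V+(1-\ep)D_Y+(mN+\ff+\ep D_Y)\]
is ample. By Theorem~\ref{semipos}, $\mathcal E_m$ becomes nef when twisted by one point. The same holds after every finite base change, so $\mathcal E_m$ is nef.

Suppose that $\mathcal E_m$ has a subbundle of positive degree. Then it has an ample subbundle, and taking symmetric powers shows that $jmN-\ff$ is effective for some $j$. This contradicts $N^d\cdot(jmN-\ff)<0$. So $\mathcal E_m$ is semistable of degree zero. Let $E$ be a component of $D_Y$. The image of $\mathcal E_m$ in $f_*\cO_E(mN)$ is nef, and the same argument on $E$ shows that it is semistable of degree zero as well.

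Semistable bundles of degree zero on a curve carry canonical flat connections, compatible with morphisms and tensor products \cite[\S3]{Sim92}, cf.\ \cite[\S2]{Cao19}. Hence $\bigoplus\mathcal E_m$ is a flat bundle of graded algebras, in which the ideal of $D_Y$ is flat. Thus $(Y,D_Y,N)\to\Gamma$ is a flat bundle.

After an \'etale base change, the Zariski closure of the monodromy is a connected linear algebraic group. It contains no copy of $\mathbb G_a$, because $F\setminus D_F$ has logarithmic Kodaira dimension zero. So it is a torus, and we let $T$ be its image in $\Aut(F,D_F)$. Logarithmic forms inject into $H^*(F\setminus D_F,\C)$, so $T$ fixes the logarithmic volume form. Hence $K_{Y/\Gamma}+D_Y\sim0$, and $V=0$ by \eqref{adj}. This proves $(1)$.

\medskip
{\bf Step 3.} \emph{The normal directions.}

A faithful torus action is generically free, so there is an invariant dense open set $T\times F'\subset F\setminus D_F$. Every line bundle $G$ on $Y$ restricts on $P\times F'$ to the pull back of a line bundle on $\Gamma\times F'$. Let $e(G)$ be the degree of the latter on $\Gamma\times\{y\}$.

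Line bundles of degree zero on $\Gamma$ are unitary flat. So $P$ reduces to a flat bundle $P_c$ under the maximal compact subgroup $T_c$, and $c_1(N)$ is represented by the flat extension of a $T_c$-invariant K\"ahler form on $F$. The Haar probability measure of $T_c$ defines a closed form $\vartheta$ on $P_c$. Each $x\in F$ gives a map $j_x:P_c\to Y$. By Stokes' formula, $\int_{P_c}j_x^*c_1(G)\wedge\vartheta$ does not depend on $x$, and it equals $e(G)$ for $x\in T\times F'$. Averaging over $x$, we find $e(G)=G\cdot N^d/\ff\cdot N^d$. Now $(2)$ follows from \eqref{signs} and \eqref{gamma}.
\end{proof}

The variety $Y_X$ may be singular. The next lemma shows that it is smooth along enough of $Y$.

\begin{lem}\label{regular}
Let $Y$ be as in Proposition~\ref{flat} and let $Y^\circ\subset Y\setminus D_Y$ be the set where $\sigma_W\circ\nu\ne0$. Then $Y^\circ$ meets every fiber of $f$, and it coincides with $Y\setminus D_Y$ away from finitely many fibers. The map $Y^\circ\to Y_X$ is an embedding. Along its image $Y_X$ is smooth, and the pull backs of the $D_i$, $i\in I(Y)$, are smooth transverse divisors cutting out $Y^\circ$.
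\end{lem}

\begin{proof}
The section $\sigma_W$ has no zero over $B_0$. Since $f$ is smooth and $V=0$, the second arrow of \eqref{factor} is an isomorphism. Since $\nu$ is finite, the first arrow is onto at the general point of every fiber. This gives the first assertion.

Let $y\in Y^\circ$. Near $\nu(y)$, the foliation $\mathcal F_X$ is defined by a submersion $p:O\to\C^q$, whose restriction to $W$ is still a submersion. The map $p\circ\nu$ is locally constant on the fibers of $f$, so it factors through a germ $\Gamma\to\C^q$. The manifold $O\times_{\C^q}\Gamma$ is a local branch of the closure of $X_0\times_B\Gamma$. It therefore gives a chart of the normalization $Y_X$. Likewise $(O\cap W)\times_{\C^q}\Gamma$ gives a chart of $Y$ at $y$. The remaining assertions can be read in these charts.
\end{proof}

\subsection{Case of a boundary stratum}

\begin{lem}\label{hartogs}
Let $S$ be a smooth hypersurface in a complex manifold $\mathcal Y$. Let $\rho\ge0$ be a smooth function on $S$ such that $\{\rho\le1\}$ is compact and $d\rho\ne0$ where $\rho>0$. Assume that $S$ has a smooth foliation by complex curves, along which $\rho$ is constant and some metric on $\cO(S)|_S$ has negative curvature. Extend the metric to $\cO(S)$, and set $t=-\log|s|^2$, where $s$ is the canonical section.

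Then $\{\rho=0\}$ has a neighborhood in $\mathcal Y$ with the following property. If $\theta$ is a smooth $(1,1)$-form on $\mathcal Y$ and $\varphi\in C^\infty(\mathcal Y\setminus S)$ satisfies $\theta+dd^c\varphi\ge0$, then $\varphi\le Ct+C'$ on this neighborhood. One can take $C=0$ if $\theta=0$.
\end{lem}

\begin{proof}
Extend $\rho$ by a retraction to a tubular neighborhood of $S$, and set $\chi=\rho-\frac12-\frac1t$. For $t_0$ large and $t_1>t_0$, the set
\[K:=\{t_0\le t\le t_1,\ \chi\le0\}\]
is compact. The distribution $\ker\partial t$ extends smoothly across $S$, where it equals $T_S$. Near $\{\frac12\le\rho\le1\}$, the form $\partial\rho$ does not vanish on it. So at each point of $K$ there is a $(1,0)$-vector $\zeta$ within $O(|s|)$ of a unit vector tangent to the foliation, with $\partial t(\zeta)=0$, and also $\partial\rho(\zeta)=0$ if $\chi=0$ at that point. If $t_0$ is large, then for some fixed $c>0$
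\[dd^ct(\zeta,\bar\zeta)\le-c,\qquad dd^c\chi(\zeta,\bar\zeta)\le O(e^{-t/2})-ct^{-2}<0 .\]

Choose $C$ so that $dd^c(\varphi-Ct)(\zeta,\bar\zeta)>0$ for all these vectors. If $\theta=0$, any $C>0$ will do. Suppose that the maximum of $\varphi-Ct$ on $K$ is attained at a point where $t>t_0$. If $\chi=0$ there, then $\partial t$ and $\partial\chi$ are linearly independent. So we can find a germ of holomorphic curve tangent to $\zeta$ along which the $(2,0)$-part of the Hessian of $t$ vanishes, and also that of $\chi$ if $\chi=0$. This germ stays in $K$, and $\varphi-Ct$ is strictly subharmonic on it. This is a contradiction.

The maximum is therefore attained on $\{t=t_0\}$. Let $t_1\to\infty$, and then $C\to0$ if $\theta=0$.
\end{proof}

\begin{prop}\label{concave}
Let $H$ be a very ample divisor on $B$, and let $\Gamma_0$ be a very general intersection of $q-1$ members of $|H|$. If the stratum $Y$ of Proposition~\ref{flat} is not $Y_X$, then there is a map $\iota$ as in Theorem~\ref{thm C}.
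\end{prop}

\begin{proof}
Let $-e_i<0$, $i\in I(Y)$, be the degrees in Proposition~\ref{flat}~(2). Let $v$ be the primitive vector of positive integers proportional to $(e_i)$. By Lemma~\ref{regular}, we can perform the toroidal blow up of $Y_X$ along $Y^\circ$ with weights $v$. Let $S$ be the part of the exceptional divisor which lies over $Y^\circ\cap(P\times F')$ and off the strict transforms of the $D_i$. The blow up is smooth along $S$, because $v$ is primitive.

The map $S\to Y^\circ\cap(P\times F')$ is a principal torus bundle. Its characters give the line bundles $\cO(\sum m_iD_i)$ with $m\cdot v=0$. The normal bundle of $S$ is the pull back of $\cO(\sum m_iD_i)$ for any $m$ with $m\cdot v=1$. After shrinking $F'$, we thus have the following.
\begin{itemize}
\item $S$ is open in a principal torus bundle $P'\to\Gamma\times F'$ of degree zero on each curve $\Gamma\times\{y\}$.
\item The normal bundle of $S$ comes from a line bundle on $\Gamma\times F'$ of negative degree on these curves.
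\item Over each of these curves, $P'\setminus S$ is a union of proper algebraic subsets of finitely many fibers.
\end{itemize}

These statements are algebraic. A very general $\Gamma_0$ is isomorphic to the geometric generic curve of its family, over a countable field of definition of our data. So the construction spreads out over a finite cover of a dense open subset of the parameter space. Restrict it to a general subfamily of dimension $q-1$, whose total space is generically \'etale over $B$. We obtain a smooth $n$-fold $\mathcal Y$, a smooth divisor which we still call $S$, and a generically finite map $g:\mathcal Y\to X$. After shrinking $\mathcal Y$ around $S$, we have $g^{-1}(D)=S$. The form $g^*\Omega$ has a simple pole along $S$, since the blow up is toroidal. The three properties above hold with $\Gamma\times F'$ replaced by a smooth family of projective curves $\mathcal C\to Q$.

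Restrict to a coordinate ball in $Q$, with coordinate $y$. Choose a basis of $k$ characters of the torus, and smooth metrics on the corresponding line bundles which are flat along the curves. Choose a metric on the normal bundle which comes from $\mathcal C$ and has negative curvature along the curves. The flat connections along the curves define a smooth foliation of $P'$ by complex curves. The logarithms of the norms give a proper map $(y,\ell)$ from $P'$ to the product of the ball with $\R^k$, which is constant on the leaves.

The amoeba of a proper algebraic subset of $(\C^*)^k$ is not all of $\R^k$. By the third property, there is thus $\ell_0$ such that the compact set $\{y=0,\ell=\ell_0\}$ lies in $S$. Lemma~\ref{hartogs} applies to $\rho=A(|y|^2+|\ell-\ell_0|^2)$ for $A$ large. We take for $\iota$ the restriction of $g$ to a small polydisc, centered at a general point of $S$ in the neighborhood given by the lemma.
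\end{proof}

\subsection{Case of the top stratum}

\begin{proof}[Proof of Theorem~\ref{thm C}]
Assume that there is no map $\iota$ for $X$. Then there is none for any finite \'etale cover of $X$. By Proposition~\ref{concave}, the stratum $Y_X$ satisfies Proposition~\ref{flat}~(1) for every $H$ and very general $\Gamma_0$, and the same is true on these covers. We show that $(X,D)$ decomposes. Now $F$ is rationally connected, and $T$ denotes the torus $\Aut^\circ(F,D_F)$.

\medskip
{\bf Step 1.} \emph{Local triviality in codimension one.}

Let $\mathcal G$ be the normalization of the graph of $\pi$. Choose a normal finite cover $\widetilde B\to B$ such that the normalized pull back $\widetilde{\mathcal G}\to\widetilde B$ has reduced fibers in codimension one. We can take $\Gamma$ to dominate the inverse image of $\Gamma_0$ in $\widetilde B$. By Bertini's theorem, $Y_X=\widetilde{\mathcal G}\times_{\widetilde B}\Gamma$. So the fibers of $\widetilde{\mathcal G}$ along $\Gamma$ are isomorphic as pairs polarized by a fixed ample divisor on $X$. Such curves join two very general points and meet every divisor. Therefore $\widetilde{\mathcal G}$ is a locally trivial bundle of polarized pairs over an open set $\widetilde B^\circ$ whose complement has codimension at least two.

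Let $E\subset X$ be a prime divisor which does not dominate $B$. By Lemma~\ref{mrc}~(2), it gives a reduced component of the fiber of $\mathcal G$ over a point of codimension one. That fiber is irreducible, since the fibers of $\widetilde{\mathcal G}$ over $\widetilde B^\circ$ are. So near this point $\widetilde{\mathcal G}$ is the ordinary base change of $\mathcal G$, and $\mathcal G\to X$ contracts no divisor, hence is an open immersion. We conclude that there are open sets $B^\circ\subset B_{\rm reg}$ and $X^\circ\subset X$ such that $(X^\circ,D)\to B^\circ$ is a locally trivial bundle of polarized pairs and $X\setminus X^\circ$ has codimension at least two.

\medskip
{\bf Step 2.} \emph{A flat connection.}

The structure group of this bundle is a finite extension of $T$. It reduces to $T$ on a finite \'etale cover of $B^\circ$. The induced cover of $X^\circ$ extends to an \'etale cover of $X$, by purity. Replace $X$ by this cover and repeat Step 1. Now $X^\circ=P^\circ\times_TF$ for a principal $T$-bundle $P^\circ$ on $B^\circ$, namely a connected component of the scheme of isomorphisms of the fibers with $(F,D_F)$. Its pull back extends to a principal $T$-bundle $\widetilde P$ on $\widetilde B^\circ$. By Proposition~\ref{flat}~(1), $\widetilde P$ has degree zero on the curves $\Gamma$, for every $H$.

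Fix a character $\chi$ of $T$. The norm of the line bundle $\widetilde P_\chi$ is a Weil divisor class $G$ on $B$, and it restricts to a positive power of $P^\circ_\chi$ on $B^\circ$. It is $\Q$-Cartier, and $G\cdot H^{q-1}=0$ for all very ample $H$. By the Hodge index theorem, $G\equiv0$. Thus $P^\circ_\chi$ has a flat hermitian metric, and $P^\circ$ has a flat connection with monodromy in the compact torus $T_c$.

\medskip
{\bf Step 3.} \emph{Conclusion.}

The connection gives a holomorphic splitting $T_{X^\circ}=\mathcal F_X\oplus\mathcal H$, where $\mathcal H$ is integrable and tangent to $D$. The corresponding projector extends to $X$ by Hartogs' theorem, and so does the splitting. Hence $\mathcal F_X$ is a regular foliation with a compact rationally connected leaf. By \cite[Corollary~2.11]{Hor07}, it is defined by a smooth morphism $X\to B_1$. We have $c_1(B_1)=0$ by Lemma~\ref{mrc}~(1).

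The foliation $\mathcal H$ makes $(X,D)\to B_1$ a flat bundle. Its monodromy lies in $T_c$, because $B^\circ$ is Zariski open in $B_1$. By \cite{Bea83}, $B_1$ has a finite \'etale cover $Z\times\C^g/\Lambda$ with $Z$ simply connected. Pulling back to it gives the decomposition.
\end{proof}

\section{Geometry of pairs with a complete metric}

\begin{setup}
In the Main Setup, we assume that $M$ carries a complete admissible K\"ahler metric $\om=\theta+dd^c\varphi$ with $\Ric\om\ge0$.
\end{setup}

\subsection{Decomposition and Albanese map}
Let $M'\to M$ be a connected finite \'etale cover. The normalization of $X$ in $M'$ is toroidal. A toroidal resolution of it is a log Calabi--Yau manifold $(X',D')$ with $X'\setminus D'=M'$.

\begin{prop}\label{covers}
Every such pair $(X',D')$ decomposes.
\end{prop}

\begin{proof}
Suppose not. Let $\iota:U\to X$ be the composition of $X'\to X$ with the map given by Theorem~\ref{thm C}, restricted to a smaller polydisc. Adding $\varphi\circ\iota+C\log|z_1|$ to a potential of $\iota^*\theta$ gives a potential $\phi$ of $\iota^*\om$ which is bounded above. So $\phi$ is psh on $U$. The function $\log(i^{n^2}\Omega\wedge\overline\Omega/\om^n)$ has $dd^c$ equal to $\Ric\om\ge0$, so its pull back by $\iota$ is bounded above as well. Hence $\iota|_{U^*}$ is a cusp.

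In case (a) of Definition~\ref{def adm}, a multiple of $\om$ is the curvature of a hermitian line bundle, and this contradicts Theorem~\ref{thm B}.

In case (b), let $\tau=-\log|s_D|^2\ge0$ for a smooth metric on $\cO_X(D)$. Then $\Delta\tau$ is bounded, so $\tau\le C(1+r^2)$ by (M2) and (M1). Fix $z_2,\dots,z_n$ and write $z_1=e^{-x+i\vartheta}$. The punctured disc has finite area near the origin, so $\int^\infty|\partial_x\iota|^2dx<\infty$ for some $\vartheta$. Along this path $r=o(\sqrt x)$ by Cauchy--Schwarz, whereas $\tau\ge x-C$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm A}, items $(1)$ and $(2)$]
Item $(1)$ is the case $M'=M$. We may take the cover $X'\to X$ of Definition~\ref{def dec} to be Galois. The translations of $\C^g$ show that
\[H^0(X',T_{X'}(-\log D'))\longrightarrow H^0(X',\Omega^1_{X'})^\vee\]
is onto. Taking Galois invariants, we see that every constant vector field on $\mathrm{Alb}(X)$ lifts to a logarithmic vector field on $X$. The flows of these lifts trivialize $(X,D)\to\mathrm{Alb}(X)$ locally.
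\end{proof}

\subsection{Fundamental group}

\begin{proof}[Proof of Theorem~\ref{thm A}, item $(3)$]
The group $\pi_1(M)$ is finitely generated, hence virtually nilpotent by \cite{Mil68,Gro81}. By Proposition~\ref{covers}, we may pass to a finite cover and assume that it is torsion free nilpotent and that the pair has the form given in Definition~\ref{def dec}. A flat $T_c$-bundle over a torus is topologically trivial. So $\pi_1(M)=\Lambda\times\Pi$ with $\Pi=\pi_1(F\setminus D_F)$.

Since $H^1(F,\cO_F)=0$, we have $H^1(\Pi,\C)=H^0(F,\Omega^1_F(\log D_F))$. The quasi-Albanese map of $F\setminus D_F$ is dominant \cite[Theorem~28]{Kaw81}. So $\Lambda^2H^1(\Pi,\C)$ injects into $H^0(F,\Omega_F^2(\log D_F))$, hence into $H^2(F\setminus D_F,\C)$. Thus the cup product $\Lambda^2H^1(\Pi,\C)\to H^2(\Pi,\C)$ is injective. Its kernel is dual to $(\Pi_2/\Pi_3)\otimes\C$, where $\Pi_\bullet$ is the lower central series. A finitely generated torsion free nilpotent group with $\Pi_2/\Pi_3$ finite is abelian.
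\end{proof}

\subsection{Bochner principle}
The following result is due to Hein \cite{Hei19} when $N=\C^m$ and the metric is Ricci flat and uniformly equivalent to a standard product metric. Li, Li and Zhang \cite{LLZ20} gave a proof based on mean values. We replace uniform equivalence by completeness.

\begin{prop}\label{liouville}
Let $Z$ be a compact simply connected K\"ahler manifold with trivial canonical bundle, and let $N$ be a connected complex manifold. Every complete K\"ahler metric $\om$ on $Z\times N$ with $\Ric\om\ge0$ is the product of a Ricci flat metric on $Z$ and a metric on $N$.
\end{prop}

\begin{proof}
Let $p=\dim Z$ and $n=\dim(Z\times N)$. Let $m_Z$ be the probability measure given by the holomorphic volume form of $Z$. Locally over $N$, the Ricci potential is psh, hence constant along $Z$. So $dV=m_Z\otimes m_N$ for a volume form $m_N$ on $N$, and $\Ric\om$ is pulled back from $N$.

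Let $\xi$ be a generator of $\Lambda^pT_Z$, viewed as a $p$-vector field on $Z\times N$. Bochner's formula gives $\Delta|\xi|^2=|\nabla\xi|^2$, and $|\xi|$ is subharmonic. The restrictions $\om_y:=\om|_{Z\times\{y\}}$ are cohomologous, so we can normalize $\xi$ by
\begin{equation}\label{mean one}
\int_{Z\times\{y\}}|\xi|^2dm_Z=1\qquad\text{for all }y\in N .
\end{equation}

Let $r_y$ be the restriction of $r$ to $Z\times\{y\}$, and let $\bar r(y)$ be its mean. We have $dr_y\wedge d^cr_y\le C\om_y$. By Lelong's monotonicity formula, the mass of $\om_y$ on a ball of radius $s$ for a fixed metric on $Z$ is at most $Cs^{2p-2}$. By Poincar\'e's inequality, the functions $r_y$ are thus bounded in $\mathrm{BMO}(Z)$, cf.\ \cite{Vig07}. The John--Nirenberg inequality gives
\[m_Z\{|r_y-\bar r(y)|\ge s\}\le Ce^{-cs},\]
uniformly in $y$. Fix $\ep>0$ and set $v(R)=m_N\{\bar r\le R\}$. Then $v(R)\le(1+o(1))\vol(B_{(1+\ep)R})$, and in particular $v$ has polynomial growth. By \eqref{mean one} and Cauchy--Schwarz,
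\[\int_{B_R}|\xi|\,dV\le\int_Nm_Z\{r_y<R\}^{1/2}\,dm_N(y)\le v((1+\ep)R)+o(1).\]
By Bishop--Gromov, $\limsup_{R\to\infty}\fint_{B_R}|\xi|\le(1+\ep)^{4n}$.

Now (M1) shows that $|\xi|$ is bounded. Applying \eqref{mean zero} to $\sup|\xi|-|\xi|$ and letting $\ep\to0$, we get $|\xi|\le1$. By \eqref{mean one}, $|\xi|\equiv1$, so $\xi$ is parallel. Hence $T_Z$ is a parallel subbundle. Its orthogonal complement is the graph of a holomorphic map $T_N\to T_Z$, which vanishes because $Z$ has no nonzero holomorphic vector field. So $\om$ is a product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm A}, item $(4)$]
The first assertion follows from Proposition~\ref{liouville}. If $\pi_1(X)$ is finite, then $g=0$ and $X'=Z\times F$. A rationally connected manifold has no nonzero covariant holomorphic tensor of positive degree. So sections of $\Omega_{X'}^{\otimes m}$ come from $Z$, where they are parallel. If $D\ne0$, then $\dim F>0$, and irreducibility of the restricted holonomy forces $Z$ to be a point. Then $X$ is covered by $F$, so it is rationally connected.
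\end{proof}

\end{document}
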